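\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\tm}{\mathtt m}
\newcommand{\td}{\mathtt d}
\newcommand{\ta}{\mathtt a}
\newcommand{\tb}{\mathtt b}
\newcommand{\tc}{\mathtt c}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\rl}{\mathrm l}
\newcommand{\rr}{\mathrm r}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\jap}[1]{\langle #1\rangle}

\begin{document}

\title[Stability of the nonlinear Aubry--Andr\'e chain]{Sub-exponential stability at positive energy density and slow spreading for the nonlinear Aubry--Andr\'e chain}
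\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the infinite Klein--Gordon chain with the quasi-periodic potential of Aubry and Andr\'e, in the whole localized regime and for every phase. For all masses outside a set of Hausdorff dimension zero, every solution of size $\e$ in the sup norm, with no decay at infinity, stays of size $\e^{1-\eta}$ up to times $\exp(c|\ln\e|^{3/2}/\sqrt{\ln|\ln\e|})$. We also prove two results valid for large data and all large times. The amplitude of a solution cannot decay like a power of $t$. Moreover, if a wave packet stays below a negative power of the distance from the origin, its second moment grows more slowly than any power of $t$. This excludes, for these chains, the subdiffusive scenario suggested by simulations. The proof combines a one-parameter Diophantine condition with a normal form that produces barriers for the energy current at bounded distances.
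\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The object of this paper is the infinite Klein--Gordon chain
\begin{equation}\label{eq:chain}
\begin{gathered}
\ddot u_x-(u_{x+1}-2u_x+u_{x-1})+(\tm+V^\theta_x)u_x+F'(u_x)=0,\qquad x\in\Z,\\
V_x^\theta:=2\lambda\big(1+\cos2\pi(\theta+x\alpha)\big),
\end{gathered}
\end{equation}
where $u_x(t)\in\R$, $\tm>0$ and $\theta\in\R$. We assume throughout that
\begin{equation}\label{eq:hyp}
\lambda>1,\qquad \|k\alpha\|\ge\kappa|k|^{-\nu}\quad\forall\,k\in\Z\setminus\{0\},
\end{equation}
for some $\kappa>0$, $\nu\ge1$, where $\|\cdot\|$ is the distance to $\Z$. The condition $\lambda>1$ describes the whole localized regime of the linear model. The function $F\in C^2(\R)$ is analytic near the origin, where $F(y)=\sum_{k\ge3}F_ky^k$; the standard example is $F=y^4/4$. We write $p=\dot u$ and regard \eqref{eq:chain} as an ODE on $\ell^\infty\times\ell^\infty$, with norm $|(u,p)|_\infty:=\sup_x(u_x^2+p_x^2)^{1/2}$. The local energy and its current,
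\begin{equation}\label{eq:energy}
e_x:=\tfrac12p_x^2+\tfrac12(\tm+V^\theta_x)u_x^2+\tfrac12(u_{x+1}-u_x)^2+F(u_x),
\qquad J_x:=(u_x-u_{x+1})p_{x+1},
\end{equation}
satisfy $\dot e_x=J_{x-1}-J_x$. We are concerned with two questions.

The first is whether stability estimates of Nekhoroshev type survive in the \emph{thermodynamic limit}: if every oscillator starts with a small energy, how long do all of them stay small? The total energy is infinite, so its conservation does not help. The known estimates for individual solutions of infinite lattices concern localized or finite energy states \cite{BFG,BG,WZ,CSZ}. At positive energy density the results are statistical, with respect to the Gibbs measure: we refer to \cite{CM,GPP} for adiabatic invariants and to \cite{Huv,DH,DHP} for slow heat transport. For quantum spin systems, bounds valid in all states were obtained in \cite{MLL} for perturbations of a non-resonant classical Hamiltonian.

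The second question is whether the nonlinearity destroys localization by making a wave packet \emph{spread as a power of time}. For quasi-periodic lattices, subdiffusion was seen in simulations \cite{LDM,LLB} and in an experiment on cold atoms \cite{Luc}. The authors of \cite{LLB}, who treat both Schr\"odinger and Klein--Gordon chains, report the asymptotic law $t^{1/3}$ for the second moment. In the usual interpretation the packet, apart possibly from a self-trapped core, spreads evenly over a width $t^{1/6}$. For \emph{random} Klein--Gordon chains, De Roeck, Giacomin, Hannani and Huveneers \cite{DGHH} proved that the largest local energy decays more slowly than any power of $t$. The independence of the potential is lost in the quasi-periodic case. There, the rigorous results we know of concern weak coupling between sites, and give special quasi-periodic solutions \cite{GYZ,SW} or localization of $\ell^2$ data for polynomial times \cite{CSW}.

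One difficulty is the lack of parameters. A random chain has one for each frequency, whereas \eqref{eq:chain} has finitely many. Feola and Massetti \cite{FM} met the same obstacle for the beam equation on the circle. They showed that the mass alone yields a Diophantine condition whose exponent grows with the number of interacting modes, and that this suffices for sub-exponential times if the constants of the normal form are tracked. We use their idea to answer both questions for \eqref{eq:chain}.

Proposition \ref{prop:meas} provides a set $\mathfrak M\subset(0,\infty)$, depending only on $\lambda$ and $\alpha$, whose complement has \emph{Hausdorff dimension zero}. In the following statements $\tm\in\mathfrak M$, and constants may depend on $\lambda,\alpha,\tm,F$ but not on $\theta$.

\begin{theorem}{\bf (Stability at positive energy density).}\label{thm:main}
There are $\tc\ge1$ and $\e_0>0$ with the following property. Let $0<\e\le\e_0$, $L:=\ln(1/\e)$, and let $N\ge1$ be an integer with $L^{\tc N^2}\le\e^{-1/2}$. For every $\theta$ and every datum with $|(u,p)(0)|_\infty\le\e$, the solution of \eqref{eq:chain} exists for $|t|\le\e^{-N}$, and on this interval
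\begin{equation}\label{eq:main}
|(u,p)(t)|_\infty\le\e L^{\tc N^2},\qquad
\sup_{x\in\Z}\Big|\int_0^tJ_x(s)\,ds\Big|\le\e^2L^{\tc N^2}.
\end{equation}
\end{theorem}

In particular the energy of any segment of the chain, however long, changes by at most $2\e^2L^{\tc N^2}$. Choosing $N$ in terms of $\e$ gives the next result.

\begin{corollary}{\bf (Optimization).}\label{cor:opt}
Let $0<\eta\le1/2$ and let $\e$ be small enough, depending on $\eta$. Then \eqref{eq:main} holds with right hand sides $\e^{1-\eta}$ and $\e^{2-\eta}$ for
\[
|t|\le\exp\Big(\frac12\sqrt{\frac\eta\tc}\,\frac{L^{3/2}}{\sqrt{\ln L}}\Big).
\]
\end{corollary}

Our last result requires no smallness. Set $\varphi(t):=(\ln t)^{2/3}(\ln\ln t)^{1/3}$, so that $e^{C\varphi(t)}=o(t^a)$ for all $C,a>0$.

\begin{theorem}{\bf (Slow spreading).}\label{thm:spread}
Let $\theta$ be arbitrary.

$(i)$ There is $C>0$ such that every nonzero solution of \eqref{eq:chain} defined on $[0,\infty)$ satisfies $|(u,p)(t)|_\infty\ge e^{-C\varphi(t)}$ for all large $t$.

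$(ii)$ Let $F\ge0$ and $\sum_x(1+x^2)e_x(0)<\infty$. Assume that, for some $\beta>0$,
\begin{equation}\label{eq:tail}
\sup_{t\ge0}\,\sup_{x\in\Z}\,|x|^\beta\big(|u_x(t)|+|p_x(t)|\big)<\infty.
\end{equation}
Then $\sum_xx^2e_x(t)\le e^{C_\beta\varphi(t)}$ for all large $t$.
\end{theorem}

\subsection*{Remarks on Theorems \ref{thm:main} and \ref{thm:spread}}

\begin{enumerate}[a),leftmargin=*]
\item \emph{Subdiffusion.} In the scenario recalled above, the amplitude at a distant site $x$ never much exceeds $|x|^{-1/2}$. Thus \eqref{eq:tail} holds, with or without a self-trapped core, and by $(ii)$ the law $t^{1/3}$ cannot persist. For $F\ge0$ and finite energy, $(i)$ shows with no further assumption that the participation number $(\sum e_x)^2/\sum e_x^2$ is at most $e^{C\varphi(t)}$ for large $t$.

\item \emph{The role of quasi-periodicity.} To our knowledge, Theorem \ref{thm:main} is the first stability result beyond all polynomial times for \emph{all} small bounded states of an infinite anharmonic chain with fixed coupling. It is false for a constant potential. There, linear waves issued from one site decay like $t^{-1/3}$ \cite{SK}, so a one-site datum of size $\e^{9/10}$ falls below $\e$ in a time $O(\e^{-3/10})$, during which the nonlinear correction is $O(\e^{3/2})$ in $\ell^2$. Reversing time contradicts \eqref{eq:main}. The theorem also fails almost surely for bounded i.i.d.\ potentials, which contain arbitrarily long, arbitrarily flat stretches.

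\item \emph{The method.} From \cite{FM} we take the form of the Diophantine condition and the use of weighted majorant norms with explicit dependence on the order. The underlying Vandermonde argument goes back to \cite{Bam}; it is used on lattices in \cite{SW}. Writing a current as a time derivative plus a small error is the strategy of \cite{Huv,DHP,DGHH}, and normal forms on a barrier occur in \cite{WZ}. Our point is that non-resonance is needed at \emph{one} reference phase only. The normal form at that phase tolerates a small change of the potential, and every orbit $\theta+x\alpha$ returns near it with bounded gaps. The time scale of Corollary \ref{cor:opt} is the one recently obtained in \cite{YL} for Gevrey solutions of one-parameter PDEs on the circle.

\item \emph{Limitations.} Without \eqref{eq:tail} we do not bound the second moment: we cannot exclude that a spot of amplitude $|x|^{-o(1)}$ travels to infinity. Nor do we treat the discrete nonlinear Schr\"odinger equation, where a mass term is removed by a change of gauge.
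\end{enumerate}

\section{Eigenmodes and spaces of Hamiltonians}

We denote by $C$ positive constants depending only on $\lambda,\alpha,\tm,F$. Multiplicative constants are often absorbed into powers such as $n^C$, $n\ge2$.

\subsection{The reference operator}
Let $V^*:=V^{1/4}$ and $(Au)_x:=-(u_{x+1}-2u_x+u_{x-1})+V_x^*u_x$. This is a bounded nonnegative operator on $\ell^2(\Z)$.

\begin{proposition}{\bf (Localized modes).}\label{prop:modes}
There are $\gamma>0$, a real orthonormal basis $(\psi_j)$ with $A\psi_j=E_j\psi_j$, and centers $x_j\in\Z$ such that, setting $\jap j:=2+|x_j|$,
\begin{equation}\label{eq:modes}
|\psi_j(x)|\le\jap j^Ce^{-2\gamma|x-x_j|},\qquad
|E_j-E_l|\ge\max(\jap j,\jap l)^{-C}\quad(j\ne l).
\end{equation}
\end{proposition}

The proof is in Appendix \ref{app}. Since the $E_j$ are bounded, their separation implies
\begin{equation}\label{eq:count}
\#\{j:\jap j\le R\}\le R^C,\qquad R\ge2.
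\end{equation}
Given $n\ge3$, let $\cJ:=\{j:|x_j|\le2n\}$ and let $\Pi$ be the orthogonal projector on the span of the $\psi_j$, $j\in\cJ$. By \eqref{eq:modes} and \eqref{eq:count},
\begin{equation}\label{eq:proj}
\sum_{|x|\le n}\sum_{y\in\Z}|(1-\Pi)(x,y)|
\le\sum_{|x|\le n}\sum_{j\notin\cJ}\jap j^Ce^{-2\gamma|x-x_j|}\le n^Ce^{-\gamma n}.
\end{equation}
For $u,p\in\ell^\infty$ we define
\[
\omega_j:=\sqrt{E_j+\tm},\qquad
z_j:=\tfrac1{\sqrt2}\big(\omega_j^{1/2}(u,\psi_j)+\mathrm i\,\omega_j^{-1/2}(p,\psi_j)\big),\qquad
D_\omega:=\sum_{j\in\cJ}\omega_j|z_j|^2,
\]
where $(u,\psi_j)=\sum_xu_x\psi_j(x)$. The variables $z=(z_j)_{j\in\cJ}$ are coordinates for the pair $(\Pi u,\Pi p)$. We write $|z|:=\max_{j\in\cJ}|z_j|$.

\subsection{Weighted majorant norms}
We work with polynomials $Q=\sum Q_{\sigma\rho}z^\sigma\bar z^\rho$ without constant or linear terms, and with the bracket
\[
\{Q,S\}=-\mathrm i\sum_{j\in\cJ}\big(\partial_{z_j}Q\,\partial_{\bar z_j}S-\partial_{\bar z_j}Q\,\partial_{z_j}S\big).
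\]
A monomial has a set of centers $X=\{x_j:\sigma_j+\rho_j>0\}$. Put
\[
d_0(X):=\max X-\min X,\quad d_\rl(X):=\max(0,\max X),\quad d_\rr(X):=\max(0,-\min X).
\]

\begin{definition}{\bf (Norms).}
For $0<r\le1$ and $\star\in\{0,\rl,\rr\}$ we set
\[
|Q|_\star:=\sum_{\sigma,\rho}|Q_{\sigma\rho}|\,r^{|\sigma|+|\rho|-2}e^{\gamma d_\star(X)}.
\]
\end{definition}

Thus $|\cdot|_0$ measures the range of an interaction, while $|\cdot|_\rl$ and $|\cdot|_\rr$ measure how well it is confined to the left and to the right of the origin. A \emph{local form at $x$} is a linear form $\sum_{j\in\cJ}(c_jz_j+\bar c_j\bar z_j)$ with $|c_j|\le C(|\psi_j(x)|+|\psi_j(x+1)|)$. Examples are $(\Pi u)_x$, $(\Pi p)_x$ and $(\Pi u)_{x+1}-(\Pi u)_x$.

\begin{lemma}\label{lem:norms}
Let $K\ge3$ and $\star\in\{0,\rl,\rr\}$.

$(i)$ If $Q,S$ have degree at most $K$, then $|\{Q,S\}|_\star\le K^2|Q|_\star|S|_0$.

$(ii)$ Let $|z|\le r$. Then $|Q(z)|\le|Q|_\star|z|^2$. If all monomials of $Q$ have degree larger than $K$, then $|Q(z)|\le|Q|_\star(|z|/r)^{K}$. If $Q$ has degree at most $K$, then
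\[
|\partial_{z_j}Q(z)|+|\partial_{\bar z_j}Q(z)|\le K\max(|Q|_\rl,|Q|_\rr)\,e^{-\gamma|x_j|}.
\]

$(iii)$ A product $Q$ of $k\ge2$ local forms at $x$ satisfies
\[
|Q|_0\le r^{k-2}n^{Ck}e^{-\gamma\max(0,|x|-2n)}.
\]
The same bound holds for $|Q|_\rl$ if $x\le0$, and for $|Q|_\rr$ if $x\ge0$.
\end{lemma}

\begin{proof}
$(i)$ The bracket of two monomials of degrees $k,k'$ has degree $k+k'-2$, and the moduli of its coefficients add up to at most $kk'$. It vanishes unless the sets of centers $X,X'$ intersect, and in that case $d_\star(X\cup X')\le d_\star(X)+d_0(X')$.

$(ii)$ These bounds are checked on monomials. For the last one, note that $x_j\in X$ implies $d_\rl(X)\ge x_j$ and $d_\rr(X)\ge-x_j$.

$(iii)$ In each of the three cases, a monomial with indices $j_1,\dots,j_k$ has $d_\star(X)\le\sum_i|x-x_{j_i}|$. By \eqref{eq:modes} and \eqref{eq:count}, $\sum_{j\in\cJ}|c_j|e^{\gamma|x-x_j|}\le n^Ce^{-\gamma\max(0,|x|-2n)}$.
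\end{proof}

\section{Small divisors}

For a nonzero, finitely supported integer vector $\ell=(\ell_j)$ we set
\[
\td(\ell):=\#\{j:\ell_j\ne0\},\qquad[\ell]:=\prod_{j:\,\ell_j\ne0}|\ell_j|\jap j\ \ge2^{\td(\ell)}.
\]

\begin{definition}{\bf (Diophantine masses).}
We denote by $\mathfrak M$ the set of $\tm>0$ for which there is $\tau\ge1$ such that $|\omega\cdot\ell|\ge[\ell]^{-\tau\td(\ell)}$ for all such $\ell$.
\end{definition}

\begin{proposition}{\bf (The exceptional set).}\label{prop:meas}
The set $(0,\infty)\setminus\mathfrak M$ has Hausdorff dimension zero.
\end{proposition}

We fix a compact interval $I\subset(0,\infty)$ and write $\phi(\tm):=\omega\cdot\ell$, $\td=\td(\ell)$. In the two proofs below constants depend on $I$ instead of $\tm$.

\begin{lemma}\label{lem:vander}
For all $\tm\in I$,
\[
\max_{0\le k<\td}|\phi^{(k)}(\tm)|\ge[\ell]^{-C},\qquad\max_{0\le k\le\td}|\phi^{(k)}(\tm)|\le[\ell]^C.
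\]
\end{lemma}

\begin{proof}
With $y_j:=\omega_j^{-2}$ we have $\phi^{(k)}=\Gamma_k\sum_j\ell_j\omega_jy_j^k$, where $\Gamma_k=\prod_{0\le i<k}(\frac12-i)$ and $\frac14\le|\Gamma_k|\le k!$. List the support of $\ell$ as $j_1,\dots,j_\td$ with $\jap{j_i}$ nondecreasing. We invert the Vandermonde system by means of
\[
\prod_{i\ge2}\frac{y-y_{j_i}}{y_{j_1}-y_{j_i}}=\sum_{k<\td}a_ky^k,
\qquad\text{which gives}\qquad
\ell_{j_1}\omega_{j_1}=\sum_{k<\td}\frac{a_k}{\Gamma_k}\phi^{(k)}.
\]
By \eqref{eq:modes}, $|y_{j_1}-y_{j_i}|\ge\jap{j_i}^{-C}$. Hence $\sum|a_k|\le[\ell]^C$, and the lower bound follows. For $k\le\td$ we have $|\phi^{(k)}|\le\td!\,C^\td[\ell]$. Finally $i\le\jap{j_i}^C$ by \eqref{eq:count}, so $\td!\le[\ell]^C$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop:meas}}]
Let $\tau$ be large, $h:=[\ell]^{-\tau\td}$, and $\mathcal B(\ell):=\{\tm\in I:|\phi|<h\}$. By Lemma \ref{lem:vander} we can cut $I$ into at most $[\ell]^C$ intervals, on each of which $|\phi^{(k)}|\ge\varsigma:=[\ell]^{-C}$ for one fixed $k<\td$. If $k=0$ the interval does not meet $\mathcal B(\ell)$.

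If $k\ge1$, each equation $\phi=\pm h$ has at most $k$ roots in the interval, so $\mathcal B(\ell)$ has at most $2k+1$ components there. On a component of length $s$, the $k$-th finite difference of step $s/k$ gives $\varsigma(s/k)^k\le2^kh$. Thus $s\le2k(h/\varsigma)^{1/k}\le[\ell]^{C-\tau}$.

Therefore $\mathcal B(\ell)$ is covered by at most $[\ell]^C$ intervals of length $[\ell]^{C-\tau}$, and $I\setminus\mathfrak M\subset\bigcup_\ell\mathcal B(\ell)$ for every $\tau$. For $a>0$, the $a$-th powers of the lengths in this cover add up to at most $\sum_\ell[\ell]^{C+a(C-\tau)}$. This tends to $0$ as $\tau\to\infty$ by dominated convergence, since by \eqref{eq:count}
\[
\sum_\ell[\ell]^{-\tau_0}\le\prod_j\big(1+4\jap j^{-\tau_0}\big)<\infty
\]
for large $\tau_0$.
\end{proof}

From now on $\tm\in\mathfrak M$ is fixed. If $\ell$ is supported in $\cJ$ and $0<\sum|\ell_j|\le K\le n$, then $[\ell]\le n^{3K}$, and therefore
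\begin{equation}\label{eq:delta}
|\omega\cdot\ell|\ge\delta:=n^{-3\tau K^2}.
\end{equation}

\section{Homological equation and Birkhoff normal form}

Let $3\le K\le n$. We denote by $\mathfrak g$ the space of real-valued polynomials whose monomials have degrees between $2$ and $K$, and by $[Q,S]$ the bracket $\{Q,S\}$ truncated at degree $K$. The polynomials of order larger than $K$ form an ideal, so $\mathfrak g$ is a finite dimensional Lie algebra. With $\ad_SQ:=[Q,S]$, the map $e^{\ad_S}$ is an automorphism of $\mathfrak g$. Note that the perturbation below may contain quadratic terms.

\begin{proposition}{\bf (Birkhoff normal form).}\label{prop:BNF}
Let $P\in\mathfrak g$ with $8K^2|P|_0\le\delta$. There are $S,Z\in\mathfrak g$, with $Z$ depending only on the actions $|z_j|^2$, such that
\[
e^{\ad_S}(D_\omega+P)=D_\omega+Z,\qquad K^2|S|_0\le\tfrac14,\qquad|Z|_0\le2|P|_0.
\]
\end{proposition}

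\begin{proof}
Let $\Pi_{\mathcal R}$ be the projection on the monomials with $\sigma\ne\rho$, and let $Y\in\Pi_{\mathcal R}\mathfrak g$ with $|Y|_0\le2|P|_0$. The homological equation $[D_\omega,S]=-Y$ is solved by $S_{\sigma\rho}=\mathrm iY_{\sigma\rho}/(\omega\cdot(\sigma-\rho))$ for $\sigma\neq\rho$, $S_{\sigma\sigma}=0$. By \eqref{eq:delta}, $K^2|S|_0\le1/4$. We have
\[
e^{\ad_S}(D_\omega+P)=D_\omega-Y+\mathcal N(Y),\qquad
\mathcal N(Y):=P+\sum_{l\ge1}\ad_S^l\Big(\frac P{l!}-\frac Y{(l+1)!}\Big).
\]
By Lemma \ref{lem:norms}$(i)$, $|\mathcal N(Y)|_0\le(1+3(e^{1/4}-1))|P|_0\le2|P|_0$. So $Y\mapsto\Pi_{\mathcal R}\mathcal N(Y)$ is a continuous map of a closed ball into itself, and has a fixed point by Brouwer's theorem. We take $Z:=(1-\Pi_{\mathcal R})\mathcal N(Y)$.
\end{proof}

\begin{corollary}{\bf (Splitting of the energy).}\label{cor:split}
Under the same assumption, $D_\omega+P=Q^\rl+Q^\rr$ with $Q^\rl,Q^\rr\in\mathfrak g$ and
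\[
[Q^\rl,D_\omega+P]=0,\qquad|Q^\rl|_\rl+|Q^\rr|_\rr\le n^C.
\]
\end{corollary}

\begin{proof}
Write $D_\omega+Z=Z^\rl+Z^\rr$, where $Z^\rl$ collects the monomials with $\max X\le0$. These have $d_\rl=0$, and the others have $d_\rr\le d_0$. Hence $|Z^\rl|_\rl+|Z^\rr|_\rr\le|D_\omega+Z|_0\le n^C$. Functions of the actions commute, so $[Z^\rl,D_\omega+Z]=0$. Set $Q^\star:=e^{-\ad_S}Z^\star$. Lemma \ref{lem:norms}$(i)$ gives $|Q^\star|_\star\le e^{1/4}|Z^\star|_\star$.
\end{proof}

\section{Barriers for the energy current}

\begin{proposition}{\bf (Barriers).}\label{prop:barrier}
There are $\tb\ge1$ and $\zeta_0>0$ with the following property. Let $0<\zeta\le\zeta_0$, $\Lambda:=\ln(1/\zeta)$, $n:=\lceil\Lambda^2\rceil$, and let $N\ge1$ be an integer with $\Lambda^{\tb N^2}\le\zeta^{-1}$. For every $\theta$, any interval of length $\Lambda^{\tb N^2}$ contains a site $b$ for which there is a real polynomial $\Phi_b$ on $\ell^\infty\times\ell^\infty$ satisfying
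\begin{equation}\label{eq:barrier}
\Big|J_b-\frac d{dt}\Phi_b\Big|\le\zeta^N,\qquad
|\Phi_b|\le n^\tb\sum_{|x-b|\le3n}(u_x^2+p_x^2)+\zeta^N
\end{equation}
along any solution of \eqref{eq:chain}, at all times at which
\begin{equation}\label{eq:local}
\sup_{|x-b|\le3n}(u_x^2+p_x^2)\le\zeta^2,\qquad
\sup_{x\in\Z}\big(|u_x|+|p_x|+|F'(u_x)|\big)\le n.
\end{equation}
\end{proposition}

We call $b$ a \emph{$(\zeta,N)$-barrier}, and $[b-3n,b+3n]$ its \emph{window}.

\begin{proof}
Put $K:=2N+2$ and $r:=n^{-\ta K^2}$. We choose $\ta$ large, then $\tb$ large, then $\zeta_0$ small; the constants $C$ below do not depend on these choices. The hypothesis implies $N\le\sqrt\Lambda$, and we may assume
\begin{equation}\label{eq:param}
K\le n,\qquad\zeta\le r^4,\qquad e^{-\gamma n}\le\Theta:=\zeta^{K/2}=\zeta^{N+1}.
\end{equation}
Since $n^C\zeta\le1$ for small $\zeta$, it suffices to prove \eqref{eq:barrier} with errors $n^C\Theta$.

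\smallskip\noindent{\bf Step 1: choice of the site.}
Let $h:=r/(4\pi\lambda)$, and let $q$ be the first continued fraction denominator of $\alpha$ with $q\ge2/h$. By \eqref{eq:hyp}, $q\le\kappa^{-1}(2/h)^\nu\le\Lambda^{\tb N^2}$. Any $q$ consecutive points of the orbit $\theta+x\alpha$ are $2/q$-dense modulo $1$. So the given interval contains a site $b$ with $\|\theta+b\alpha-\frac14\|\le h$. After a translation we may assume that $b=0$ and that $W:=V^\theta-V^*$ satisfies $\sup_x|W_x|\le r$.

\smallskip\noindent{\bf Step 2: a finite system.}
Set $U_x(y):=\frac12W_xy^2+\sum_{k=3}^KF_ky^k$ for $|x|\le n$, $U_x:=0$ otherwise, and $\cU(v):=\sum_xU_x(v_x)$. With $v:=\Pi u$ and $\xi:=\Pi p$ define
\[
e_x^\circ:=\tfrac12\xi_x^2+\tfrac12(\tm+V_x^*)v_x^2+\tfrac12(v_{x+1}-v_x)^2+U_x(v_x),
\quad\cE^\rl:=\sum_{x\le0}e_x^\circ,\quad\cE^\rr:=\sum_{x\ge1}e_x^\circ.
\]
These belong to $\mathfrak g$, and $H^\circ:=\cE^\rl+\cE^\rr=D_\omega+P$ with $P=\cU(v)$. Since $|F_k|\le C^k$, Lemma \ref{lem:norms}$(iii)$ gives, for $\ta$ large,
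\[
|P|_0\le n^Cr+\sum_{k\ge3}n^{Ck}r^{k-2}\le\frac\delta{8K^2},\qquad|\cE^\rl|_\rl+|\cE^\rr|_\rr\le n^C.
\]
So Corollary \ref{cor:split} applies, and we define
\[
\Phi_0:=Q^\rl-\cE^\rl=\cE^\rr-Q^\rr.
\]
The two expressions show that $\Phi_0$ is confined on both sides:
\begin{equation}\label{eq:twosided}
|\Phi_0|_\rl+|\Phi_0|_\rr\le n^C.
\end{equation}
By \eqref{eq:modes}, \eqref{eq:local} and \eqref{eq:param},
\begin{equation}\label{eq:z}
|z|\le C\Big(\sum_{|x|\le3n}(u_x^2+p_x^2)\Big)^{1/2}+n^C\Theta\le n^C\zeta\le r\zeta^{1/2}.
\end{equation}
With Lemma \ref{lem:norms}$(ii)$ this proves the second bound in \eqref{eq:barrier}. Moreover, by \eqref{eq:z} and \eqref{eq:proj},
\begin{equation}\label{eq:v}
\sup_x(|v_x|+|\xi_x|)\le n^C\zeta,\qquad
\sup_{|x|\le n}\big(|v_x-u_x|+|\xi_x-p_x|\big)\le n^C\Theta.
\end{equation}

\smallskip\noindent{\bf Step 3: the derivative along the finite system.}
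The polynomial $\{Q^\rl,H^\circ\}$ contains only degrees larger than $K$, and $|\{Q^\rl,H^\circ\}|_\rl\le n^C$. By \eqref{eq:z} its value is at most $n^C\Theta$.

The flow of $H^\circ$ is given by $\dot v=\xi$ and
\[
\dot\xi+(A+\tm)v+\nabla\cU(v)=(1-\Pi)\nabla\cU(v).
\]
Summing the local energy balance of this equation over $x\le0$, we get
\[
\{\cE^\rl,H^\circ\}=-(v_0-v_1)\xi_1+\sum_{x\le0}\xi_x\big((1-\Pi)\nabla\cU(v)\big)_x.
\]
The vector $\nabla\cU(v)$ is bounded and supported in $[-n,n]$, so the last sum is at most $n^C\Theta$ in modulus by \eqref{eq:proj}. Using \eqref{eq:v} in the first term, we conclude that
\begin{equation}\label{eq:finite}
|\{\Phi_0,H^\circ\}-J_0|\le n^C\Theta.
\end{equation}

\smallskip\noindent{\bf Step 4: the derivative along the chain.}
Equation \eqref{eq:chain} reads
\[
\ddot u+(A+\tm)u+\nabla\cU(v)=g,\qquad g_x:=U_x'(v_x)-W_xu_x-F'(u_x).
\]
For $|x|\le n$, \eqref{eq:v} and Taylor's formula give $|g_x|\le n^C\Theta+(C\zeta)^K\le n^C\Theta$. For $|x|>n$ we have $|g_x|\le n$. Pairing the equation with $\psi_j$, $j\in\cJ$, we see that $z$ solves the equations of $H^\circ$ with the additional term $\mathrm i(2\omega_j)^{-1/2}(g,\psi_j)$ in $\dot z_j$. By \eqref{eq:twosided} and Lemma \ref{lem:norms}$(ii)$,
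\begin{align*}
\Big|\frac d{dt}\Phi_0-\{\Phi_0,H^\circ\}\Big|
&\le n^C\sum_x|g_x|\sum_{j\in\cJ}e^{-2\gamma|x-x_j|-\gamma|x_j|}\\
&\le n^C\sum_x|g_x|e^{-\gamma|x|}\le n^C\Theta.
\end{align*}
Together with \eqref{eq:finite}, this proves the first bound in \eqref{eq:barrier}.
\end{proof}

\section{Times of stability}

The correction $\Phi_b$ may exceed the energy in its window, so two barriers are not enough to confine the energy between them. We therefore spread the variation of a weight over many barriers. Let $c_0:=\min(1,\tm)/4$. The inequality
\begin{equation}\label{eq:coercive}
e_x\ge c_0(u_x^2+p_x^2)\qquad\forall\,x\in\Z
\end{equation}
holds if $|(u,p)|_\infty$ is small, and also if $F\ge0$.

\begin{lemma}{\bf (Weighted energy).}\label{lem:weight}
Let $(b_i)$ be $(\zeta_i,N_i)$-barriers with disjoint windows $[b_i-3n_i,b_i+3n_i]$. Consider a solution which, between the times $0$ and $t$, satisfies \eqref{eq:coercive}, and \eqref{eq:local} for each $i$. Let $w_x>0$ be such that $w_{x+1}=w_x$ unless $x$ is one of the $b_i$, with jumps $\Delta_i:=w_{b_i+1}-w_{b_i}$ satisfying
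\begin{equation}\label{eq:jump}
|\Delta_i|\le\tfrac12c_0n_i^{-\tb}\min(w_{b_i},w_{b_i+1}).
\end{equation}
Assume that $w$ is summable, or else that there are finitely many barriers and the solution lies in $\ell^2\times\ell^2$. Then $\cW:=\sum_xw_xe_x$ satisfies
\[
\cW(t)\le3\cW(0)+2(|t|+2)\sum_i|\Delta_i|\zeta_i^{N_i}.
\]
\end{lemma}

\begin{proof}
Summation by parts gives $\dot\cW=\sum_i\Delta_iJ_{b_i}$. By \eqref{eq:barrier}, \eqref{eq:coercive}, \eqref{eq:jump} and the disjointness of the windows, $\sum_i|\Delta_i\Phi_{b_i}|\le\frac12\cW+\sum_i|\Delta_i|\zeta_i^{N_i}$. Integrating the first bound in \eqref{eq:barrier}, we find
\[
\cW(t)-\cW(0)\le\tfrac12\cW(t)+\tfrac12\cW(0)+(|t|+2)\sum_i|\Delta_i|\zeta_i^{N_i}.\qedhere
\]
\end{proof}

\subsection{Stability and proof of Theorem \ref{thm:main}}
Let $\zeta:=\e^{1/2}$ and $N':=2N+6\le8N$, so that $\zeta^{N'}=\e^{N+3}$. If $\tc\ge64\tb$, Proposition \ref{prop:barrier} provides $(\zeta,N')$-barriers $(b_i)_{i\in\Z}$ with
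\[
7n\le b_{i+1}-b_i\le G:=7n+L^{64\tb N^2}.
\]
Consider $|t|\le\e^{-N}$ such that the solution exists and satisfies $|(u,p)|_\infty\le\zeta$ between $0$ and $t$. Fix $y\in\Z$ and number the barriers so that $b_0<y\le b_1$. Put $M:=2n^\tb/c_0$ and
\[
w_x:=(1+1/M)^{-|i|}\qquad\text{for }b_i<x\le b_{i+1}.
\]
Then \eqref{eq:jump} holds, $w_y=1$, $\sum_i|\Delta_i|=2$ and $\sum_xw_x\le(2M+1)G$. Lemma \ref{lem:weight} yields
\[
c_0(u_y^2+p_y^2)(t)\le\cW(t)\le CMG\e^2+4(\e^{-N}+2)\e^{N+3}.
\]
Since $y$ is arbitrary,
\begin{equation}\label{eq:boot}
|(u,p)(t)|_\infty\le\e L^{CN^2},
\end{equation}
with $C$ independent of $\tc$. For $\tc>C$ the right hand side is smaller than $\zeta$. By continuity in $\ell^\infty\times\ell^\infty$, the solution exists and satisfies \eqref{eq:boot} for all $|t|\le\e^{-N}$.

Finally, if $b_i\le x<b_{i+1}$, then $J_x=J_{b_i}-\frac d{dt}\sum_{b_i<y\le x}e_y$. By \eqref{eq:barrier} and \eqref{eq:boot},
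\[
\Big|\int_0^tJ_x\,ds\Big|\le C(n^{\tb+1}+G)\e^2L^{2CN^2}+(\e^{-N}+2)\e^{N+3},
\]
which gives \eqref{eq:main} for $\tc$ large enough.\qed

\subsection{Optimization and proof of Corollary \ref{cor:opt}}
Let $N$ be the integer part of $\sqrt{\eta L/(\tc\ln L)}$. For small $\e$ it is at least half of this number, and $L^{\tc N^2}\le\e^{-\eta}$. The corollary follows from Theorem \ref{thm:main}, since $\e^{-N}=e^{NL}$.\qed

\subsection{Slow spreading and proof of Theorem \ref{thm:spread}}
We shall use the following consequence of the definition of $\varphi$. For fixed $B\ge1$ and large $t$,
\begin{equation}\label{eq:invert}
s\ge B\varphi(t)\quad\Longrightarrow\quad s^{3/2}(\ln s)^{-1/2}\ge B^{3/2}\ln t.
\end{equation}

$(i)$ Let $\e:=e^{-B\varphi(t)}$. By \eqref{eq:invert}, for a suitable constant $B$ the time in Corollary \ref{cor:opt} with $\eta=1/2$ exceeds $t$. If $|(u,p)(t)|_\infty\le\e$, we apply the corollary backwards from time $t$ and get $|(u,p)(0)|_\infty\le\e^{1/2}$. This is false for large $t$.

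$(ii)$ By conservation of energy the solution is global and bounded in $\ell^2\times\ell^2$. In this proof $c,c'>0$ may depend on $\beta$. For large $k$ put
\[
\zeta_k:=2^{-\beta k/2},\quad\Lambda_k:=\ln(1/\zeta_k),\quad n_k:=\lceil\Lambda_k^2\rceil,\quad N_k:=\big\lfloor c\sqrt{k/\ln k}\big\rfloor,
\]
with $c$ so small that $\Lambda_k^{\tb N_k^2}\le\min(\zeta_k^{-1},2^{k/2})$. The number $M_k:=\lceil6n_k^\tb/c_0\rceil$ grows polynomially in $k$. So, for large $k$, each of the two intervals $2^k<\pm x<2^{k+1}$ contains $M_k$ disjoint windows of $(\zeta_k,N_k)$-barriers. By \eqref{eq:tail}, these barriers satisfy \eqref{eq:local} at all times once $k$ is large.

Take large $k_1<k_2$ and keep the barriers with $k_1\le k<k_2$. Define $w$ by setting $w_0=4^{k_1}$ and multiplying by $4^{1/M_k}$ each time a barrier of scale $k$ is crossed outwards. Since $4^{1/M_k}-1\le3/M_k$, condition \eqref{eq:jump} holds. Moreover $w_x$ is within a factor $4$ of $\min(\max(x^2,4^{k_1}),4^{k_2})$, and
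\[
\sum_i|\Delta_i|\zeta_i^{N_i}\le\sum_{k\ge k_1}4^{k+2}\zeta_k^{N_k}
\le\exp\big(-c'k_1^{3/2}(\ln k_1)^{-1/2}\big).
\]
By \eqref{eq:invert} this is at most $1/t$ for $k_1=\lceil B\varphi(t)\rceil$, with $B$ depending on $\beta$. We apply Lemma \ref{lem:weight} and let $k_2\to\infty$:
\[
\sum_xx^2e_x(t)\le C\sum_x(x^2+4^{k_1})e_x(0)+C.
\]
This is the stated bound.\qed

\appendix
\section{Technical lemmata}\label{app}

Here we prove Proposition \ref{prop:modes}. Up to an additive constant and the change $u_x\mapsto(-1)^xu_x$, the operator $A$ is the almost Mathieu operator at phase $1/4$. By \eqref{eq:hyp},
\begin{equation}\label{eq:phase}
\|\tfrac12+k\alpha\|\ge(2+|k|)^{-C}\qquad\forall\,k\in\Z,
\end{equation}
because $\|\frac12+k\alpha\|\ge\frac12\|2k\alpha\|$. For a finite interval $I\subset\Z$ let $P_I(E):=\det(A|_I-E)$, with $P_\emptyset=1$. We use two known facts.

\begin{enumerate}[(F1)]
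\item The operator $A$ has an orthonormal basis of real, exponentially decaying eigenfunctions. This is Jitomirskaya's theorem \cite{Jit}, which applies under \eqref{eq:hyp} since the phase is non-resonant by \eqref{eq:phase}.
\item For every $\eta>0$ there is $C_\eta$ such that $|P_I(E)|\le C_\eta(\lambda e^\eta)^{|I|}$ for all $I$ and all $E$ in the spectrum of $A$. Indeed $P_I$ is, up to sign, an entry of a transfer matrix. The Lyapunov exponent equals $\ln\lambda$ on the spectrum \cite{BJ}, and it bounds the growth rate of transfer matrices uniformly in the phase \cite{Fur}. Uniformity in $E$ follows from submultiplicativity and compactness.
\end{enumerate}

The next two lemmata are a quantitative form of the interpolation argument of \cite{Jit}.

\begin{lemma}\label{lem:sine}
For every $\eta>0$ there is $C_\eta$ such that, for all $s\in\R$ and $k\ge1$,
\[
\prod_{0\le l<k}|2\sin\pi(s+l\alpha)|\ge C_\eta^{-1}e^{-\eta k}d,\qquad d:=\min_{0\le l<k}\|s+l\alpha\|.
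\]
\end{lemma}

\begin{proof}
Assume $d>0$. For $0<h<1$ let $f(s):=\max(\ln|2\sin\pi s|,\ln h)$, so that $\ln|2\sin\pi s|\ge f(s)-\ln_+(h/\|s\|)$. The function $f$ is continuous with nonnegative mean. By unique ergodicity, $\sum_lf(s+l\alpha)\ge-\eta k/2-C_{\eta,h}$. By \eqref{eq:hyp}, at most $1+k(2a/\kappa)^{1/\nu}$ indices $l$ satisfy $\|s+l\alpha\|\le a$, and none does if $a<d$. Integrating this count against $da/a$ on $(0,h)$ gives
\[
\sum_l\ln_+\frac h{\|s+l\alpha\|}\le\ln\frac1d+k\nu(2h/\kappa)^{1/\nu}.
\]
It remains to take $h$ small.
\end{proof}

\begin{lemma}\label{lem:twosites}
There is $C_1$ with the following property. Let $x,y,s$ be integers with $s\ge C_1\ln(2+|x|+|y|)$ and $|x-y|\ge2s$. Let $\psi,\psi'$ be eigenfunctions of $A$, possibly equal, whose eigenvalues satisfy $|E-E'|\le e^{-C_1s}$. Then
\[
|\psi(x)|\le\lambda^{-s/2}\|\psi\|_{\ell^\infty}\qquad\text{or}\qquad|\psi'(y)|\le\lambda^{-s/2}\|\psi'\|_{\ell^\infty}.
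\]
\end{lemma}

\begin{proof}
Let $k:=4s-1$, $R:=2+|x|+|y|$ and $\eta:=\frac1{100}\ln\lambda$. Let $I_c$ be the interval of $k$ sites with midpoint $c$, and $\theta_c:=\frac14+c\alpha$. As a function of $\theta_c$, the determinant $P_{I_c}(E)$ is a trigonometric polynomial with top term $\lambda^ke^{2\pi\mathrm ik\theta_c}$. It is even, by reflection of the interval. So it is a polynomial of degree $k$ in $\cos2\pi\theta_c$, with leading coefficient $(2\lambda)^k$.

Let $c,c'$ range over the $k+1$ integers in $(x-s,x+s]\cup(y-s,y+s]$. Lagrange's formula for the leading coefficient gives
\[
\lambda^k\le\sum_c\frac{|P_{I_c}(E)|}{\prod_{c'\ne c}|2\sin\pi(\theta_c+\theta_{c'})|\,|2\sin\pi(\theta_c-\theta_{c'})|}.
\]
Each denominator splits into at most six products as in Lemma \ref{lem:sine}, of length at most $k$, and with $d\ge R^{-C}$ by \eqref{eq:hyp} and \eqref{eq:phase}. For $C_1$ large, some $I=I_c$ therefore satisfies $|P_I(E)|\ge2\lambda^ke^{-7\eta k}$. Since $|P_I(E)-P_I(E')|\le C^k|E-E'|\le1$ for $C_1$ large, both $|P_I(E)|$ and $|P_I(E')|$ are at least $\lambda^ke^{-7\eta k}$.

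Suppose that $c\in(x-s,x+s]$ and write $I=[a,a']$. The intervals $[a,x-1]$ and $[x+1,a']$ have at most $k-s$ sites. Cramer's rule and (F2) give
\[
|\psi(x)|\le\frac{|P_{[x+1,a']}(E)|\,|\psi(a-1)|+|P_{[a,x-1]}(E)|\,|\psi(a'+1)|}{|P_I(E)|}
\le2C_\eta\lambda^{-s}e^{32\eta s}\|\psi\|_{\ell^\infty},
\]
which implies the first alternative. If $c\in(y-s,y+s]$, the same argument at energy $E'$ gives the second.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop:modes}}]
Take the basis in (F1), and let $x_j$ be a maximum point of $|\psi_j|$. If $|y-x_j|\ge C\ln\jap j$ with $C$ large, Lemma \ref{lem:twosites} applies with $\psi=\psi'=\psi_j$, $x=x_j$ and $s=\lfloor|y-x_j|/2\rfloor$. The first alternative is impossible, so $|\psi_j(y)|\le\lambda^{-s/2}$. For the other $y$ we use $|\psi_j(y)|\le1$. This proves the first bound in \eqref{eq:modes}, with $\gamma=\frac18\ln\lambda$. Since $1\le\|\psi_j\|_{\ell^\infty}\|\psi_j\|_{\ell^1}$, it also gives $|\psi_j(x_j)|\ge\jap j^{-C}$.

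Now let $j\ne l$, $R:=\max(\jap j,\jap l)$, $\Delta:=|E_j-E_l|$ and $s:=\lceil C_1\ln(2R)\rceil$. If $|x_j-x_l|\ge2s$, both alternatives of Lemma \ref{lem:twosites} fail at $x_j$ and $x_l$. Hence $\Delta>e^{-C_1s}\ge R^{-C}$.

If $|x_j-x_l|<2s$ we use a Wronskian argument in the spirit of \cite{KS}. The function $Y(x):=\psi_j(x)\psi_l(x+1)-\psi_j(x+1)\psi_l(x)$ vanishes at infinity, and
\[
Y(x)-Y(x-1)=(E_j-E_l)\psi_j(x)\psi_l(x).
\]
Thus $|Y|\le\Delta$. Let $a:=\psi_l(x_j)/\psi_j(x_j)$ and $\chi:=\psi_l-a\psi_j$. Then $|a|\le R^C$ and
\[
\chi(x_j)=0,\qquad|\chi(x_j+1)|\le\Delta R^C,\qquad(A-E_l)\chi=a(E_l-E_j)\psi_j.
\]
Solving the recurrence, we get $|\chi(x)|\le\Delta R^Ce^{C|x-x_j|}$. Also $\|\chi\|_{\ell^\infty}\le R^C$. Splitting the scalar product at $|x-x_j|=s'\ge2s$, we obtain
\[
1=(\chi,\psi_l)\le\Delta R^Ce^{Cs'}+R^Ce^{-2\gamma(s'-2s)}.
\]
If $s'$ is a large multiple of $\ln R$, the last term is at most $1/2$, and $\Delta\ge R^{-C}$ follows.
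\end{proof}

\end{document}
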